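\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,pifont}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\ii}{{\rm i}}
\newcommand{\tg}{\mathtt{g}}
\newcommand{\ttt}{\mathtt{t}}
\newcommand{\td}{\mathtt{d}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sgn}{\operatorname{sgn}}

\title{Density of time-periodic vortex motion\\ for the Euler equations in bounded domains}
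\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the planar Euler equations in a smooth, simply connected, bounded domain which is not a disc. We prove that every continuous $T$-periodic loop of incompressible velocity fields is a uniform limit in $L^p$, $p<2$, of exact $T$-periodic vortex patch solutions. In particular, the data of time-periodic solutions are dense, and every Euler flow on a finite time interval is approximated by periodic ones. The result on loops fails for $p\geqslant2$, and it fails in the disc. The proof constructs non-degenerate periodic orbits of point vortices in which one small and fast dipole, scattered in turn by the other vortices, steers them along prescribed paths. These orbits are then desingularized by a Nash--Moser scheme.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\D\subset\R^2$ be a simply connected bounded domain with smooth boundary. An ideal fluid filling $\D$ obeys the Euler equations
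\begin{equation}\label{Euler}
\partial_t\boldsymbol\omega+u\cdot\nabla\boldsymbol\omega=0,\qquad u=\nabla^\perp\psi,\qquad \Delta\psi=\boldsymbol\omega,\qquad\psi|_{\partial\D}=0.
\end{equation}
Bounded vorticities generate unique global solutions \cite{Y63}. We work with \emph{patch solutions}, that is, solutions of the form
$$
\boldsymbol\omega(t)=\sum_{k=1}^M\omega_k\mathbf 1_{D_k(t)},\qquad\omega_k\in\R,
$$
where the $D_k(t)$ are Jordan domains of class $C^3$ whose closures are disjoint and contained in $\D$. Their velocity is Lipschitz.

Time-periodic patch solutions have a long history. The first ones move rigidly. They are obtained by bifurcation \cite{B82} or by desingularizing relative equilibria of point vortices \cite{T85,HM17,HW22}. Non-rigid motions lead to small divisors. Berti, Hassainia and Masmoudi \cite{BHM} found quasi-periodic patches near Kirchhoff ellipses, and Hassainia, Hmidi and Masmoudi \cite{HHM} desingularized the leapfrogging of two vortex pairs. In bounded domains, Hassainia, Hmidi and Roulley \cite{HHR} desingularized most periodic orbits of a single point vortex, under a condition on the period and a spectral condition. This answered a question raised in \cite{BS18}. More recent constructions concern translating dipoles \cite{FHM} and leapfrogging rings \cite{GHH}; see also the survey \cite{G26}, and \cite{CF13,EPT} for solutions glued from radial vortices.

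Each of these works perturbs one special motion. They leave open the question of \emph{how large the set of periodic solutions is}. For Hamiltonian systems with finitely many degrees of freedom, Poincar\'e \cite[\S36]{P} suggested that every bounded motion is approximated by periodic ones, and this is true for $C^1$-generic Hamiltonian vector fields \cite{PR}. For the Euler equations there is no freedom to perturb the vector field, and in strong topologies recurrence may even fail on open sets \cite{N91,DE}.

We answer the question in the topology in which concentrated patches converge to point vortices, namely $L^p$ for the velocity with $p<2$. Let $L^p_\sigma(\D)$ be the closure of $\nabla^\perp C_c^\infty(\D)$ in $L^p$.

\begin{theorem}\label{main}
Assume that $\D$ is not a disc, and let $1\leqslant p<2$ and $T>0$. For every continuous $T$-periodic map $v:\R\to L^p_\sigma(\D)$ and every $\eta>0$, there is a $T$-periodic patch solution of \eqref{Euler} whose velocity satisfies
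$$
\sup_{t\in\R}\|u(t)-v(t)\|_{L^p(\D)}<\eta.
$$
\end{theorem}

A path on $[0,T]$ extends by reflection to a loop of period $2T$. We therefore obtain a closing lemma.

\begin{coro}
Assume that $\D$ is not a disc and let $1\leqslant p<2$. Every solution of \eqref{Euler} with velocity in $C([0,T];L^2_\sigma)$ is the limit in $C([0,T];L^p)$ of time-periodic patch solutions. For every $T>0$, the initial velocities of the $T$-periodic patch solutions are dense in $L^p_\sigma(\D)$.
\end{coro}

\begin{remark}
\begin{enumerate}
\item Both restrictions in Theorem \ref{main} are necessary. If $p\geqslant2$, a uniform limit of solutions is a weak solution, so $v$ cannot be arbitrary. In a disc centered at the origin, $\int x^\perp\cdot u\,dx$ is conserved, and so it is constant along any limit.
\item As in every desingularization of point vortices, the kinetic energy is not bounded as $\eta\to0$. We do not know whether the data of periodic solutions are dense in $L^2_\sigma(\D)$.
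\item Statements of this type are familiar for the rough, non-unique solutions produced by convex integration \cite{DS,BCK}. The solutions of Theorem \ref{main} are determined by their initial data.
\end{enumerate}
\end{remark}

Theorem \ref{main} follows from a statement on prescribed vortex motions. We write $\mathbf u_y$ for the velocity generated by a unit point vortex at $y$. A \emph{vortex loop} is a finite family of smooth periodic paths in $\D$, at distinct positions at each time, carrying non-zero circulations. It is not required to solve any equation.

\begin{theorem}\label{main2}
Assume that $\D$ is not a disc, and let $1\leqslant p<2$ and $\eta>0$. For every $T$-periodic vortex loop $(z_k,\Gamma_k)_{k\leqslant N}$ there is a $T$-periodic patch solution such that, at all times,
$$
D_k(t)\subset B(z_k(t),\eta),\quad\big|\omega_k|D_k(t)|-\Gamma_k\big|<\eta\quad(k\leqslant N),\qquad
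\Big\|u(t)-\sum_{k\leqslant N}\Gamma_k\mathbf u_{z_k(t)}\Big\|_{L^p}<\eta.
$$
\end{theorem}

Thus any periodic motion of vortices can be desingularized, at the price of additional patches whose total velocity field is small. For instance, every pure braid is traced by some of the patches of a periodic solution. No symmetry or non-degeneracy is assumed.

The proof has three steps.

\medskip
\ding{202} \textit{A controlled vortex system.} We add to the loop two families of weak vortices. The \emph{anchors} lie close to the wall, which attracts them with an adjustable force. They balance the total force and torque. The \emph{relays} form a fine static cloud. The forces still needed to follow the loop can then be written as internal forces acting on small triangles of vortices. We choose these forces so that the loop is a non-degenerate solution of the controlled system.

\medskip
\ding{203} \textit{Replacing the controls by a dipole.} We add two vortices of nearly opposite circulations at distance $O(s)$, called the \emph{messenger}. Its velocity field tends to zero in $L^p$, $p<2$, as $s\to0$. It travels on circles at speed of order $1/s$. When it meets another vortex it can be deflected by any angle, and that vortex is displaced by $O(s)$. Any itinerary can be imposed, and suitable itineraries with $O(1/s)$ encounters reproduce the controls. This gives a true periodic orbit of the point vortex system.

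Several ideas in this step have earlier sources. Shadowing chains of near-collisions goes back to Poincar\'e's solutions of the second species; see \cite{BM00}. Driving slow variables by switching between fast periodic orbits is the mechanism of \cite{GT08,BG08}. Moving dipoles are used as building blocks of weak solutions in \cite{BCK}. The three-vortex problem is solved in \cite{A79}.

\medskip
\ding{204} \textit{Desingularization.} The orbit just obtained has many vortices and no symmetry, so the results of \cite{HHM,HHR} do not apply to it. We give a proof which follows their strategy: an approximate solution, a separate treatment of the modes $\pm1$, a Nash--Moser scheme and a Cantor set of parameters. We take the parametrization of the boundaries as an unknown, with a counterterm as in \cite{M67} and an approximate inverse as in \cite{Z75}. Time translations are handled by an unfolding parameter, as in \cite{MA03}.

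\section{Point vortex motion}

We identify $\R^2$ with $\mathbb C$, so that $a\cdot b=\re(\bar ab)$ and $\nabla^\perp=\ii\nabla$. Since $u\mapsto\lambda u(\lambda t)$ preserves \eqref{Euler}, we take $T=2\pi$ and put $\T\triangleq\R/2\pi\mathbb Z$.

\subsection{Green function and Hamiltonian structure}

Write the Dirichlet Green function as $G_\D(x,y)=\frac1{2\pi}\log|x-y|+K_\D(x,y)$. Then $K_\D(x,x)=-\frac1{2\pi}\log r_\D(x)$, where $r_\D$ is the conformal radius. The Riemann map is a smooth diffeomorphism up to the boundary. Hence $r_\D$ is smooth on $\overline\D$ and vanishes simply on $\partial\D$, and $G_\D$ is smooth on $\overline\D\times\overline\D$ off the diagonal. Moreover $\mathbf u_y=\nabla^\perp G_\D(\cdot,y)$ satisfies $|\mathbf u_y(x)|\leqslant C/|x-y|$. For $p<2$ it follows that
\begin{equation}\label{cont}
y\mapsto\mathbf u_y\ \textnormal{ is continuous from $\overline\D$ to $L^p_\sigma(\D)$ and vanishes on $\partial\D$.}
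\end{equation}

Put $G_{km}\triangleq G_\D$ for $k\neq m$ and $G_{kk}\triangleq K_\D$. Point vortices $z_k$ with circulations $\Gamma_k\neq0$ move according to
\begin{equation}\label{PV}
\dot z=X_H(z),\qquad H(z)\triangleq-\tfrac12\sum_{k,m}\Gamma_k\Gamma_mG_{km}(z_k,z_m),\qquad X_f\triangleq\big(-\ii\,\Gamma_k^{-1}\nabla_kf\big)_k.
\end{equation}

\begin{definition}
A non-constant periodic solution $\xi$ of \eqref{PV} is \emph{non-degenerate} if every solution of $\dot\zeta=DX_H(\xi)\zeta$ which has the same period and satisfies $dH(\xi)\zeta=0$ is a multiple of $\dot\xi$.
\end{definition}

\begin{lemma}\label{onto}
Let $\xi$ be non-degenerate and $2\pi$-periodic, and put $\mathtt v_k\triangleq-\ii\sgn(\Gamma_k)\dot\xi_k$. Then
$$
\mathbb A(\zeta,\lambda,\mu)\triangleq\dot\zeta-DX_H(\xi)\zeta-\lambda\dot\xi-\mu\mathtt v,\qquad\lambda,\mu\in\R,
$$
has a right inverse which is bounded on every Sobolev space over $\T$.
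\end{lemma}

\begin{proof}
The range is closed and has finite codimension. Let $\zeta$ annihilate it for the pairing $\int_\T\sum_k\Gamma_k(\ii\zeta'_k)\cdot\zeta_k$. Then $\zeta$ is a periodic solution of the variational equation. Pairing with $\dot\xi$ shows that the constant $dH(\xi)\zeta$ vanishes, so $\zeta=a\dot\xi$. Pairing with $\mathtt v$ gives $a\int\sum|\Gamma_k||\dot\xi_k|^2=0$. Hence $\mathbb A$ is onto, and the bounds follow from the equation.
\end{proof}

\subsection{Scattering of a dipole}

Consider three vortices $z_+,z_-,z_0$ in the whole plane, with circulations $\tg,-\tg,\Gamma$, where $\tg>0$ and $\Gamma\neq0$. Put
$$
\delta\triangleq z_+-z_-,\qquad y\triangleq\tfrac12(z_++z_-)-z_0,\qquad\kappa\triangleq\tfrac{\tg^2}{2\pi}\cdot
$$
The next lemma says that any deflection can be achieved, however weak the vortex $z_0$ is.

\begin{lemma}\label{scatter}
There are $\Theta_0\in\R$ and a smooth family of global solutions, indexed by $\sigma>0$ and $\vartheta^\pm\in\R$ with $\sgn(\Gamma)(\vartheta^+-\vartheta^-)>\Theta_0$, such that
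$$
\delta(\tau)\to\ii\sigma e^{\ii\vartheta^\pm},\qquad y(\tau)/\tau\to\tfrac{\tg}{2\pi\sigma}e^{\ii\vartheta^\pm}\qquad\textnormal{as }\tau\to\pm\infty.
$$
Their energy is $\kappa\log\sigma$. At $\tau=0$ they cross the hypersurface $\Sigma\triangleq\{(y,\delta):y/\delta\in\R\}$ transversally, and $(\sigma,\vartheta^-,\vartheta^+)$ are local coordinates on $\Sigma$.
\end{lemma}

\begin{proof}
By a reflection and a scaling of time, we may assume $\Gamma>0$ and $\tg=1$. Put $\zeta\triangleq-y/\delta=\zeta_1+\ii\zeta_2$. The energy is $\frac1{2\pi}\log\sigma$ with $\sigma=|\delta|\,\big|\frac{\zeta+1/2}{\zeta-1/2}\big|^\Gamma$. The equations of motion give
$$
\dot\zeta=\frac{1+2\Gamma\zeta_1}{2\pi|\delta|^2}\,\ii\nabla\Psi,\qquad\frac d{d\tau}\arg\delta=\frac{\Gamma}{2\pi|\delta|^2}\re\frac1{\frac14-\zeta^2},
$$
where
$$
\Psi\triangleq\frac{\log(1+2\Gamma\zeta_1)}{2\Gamma}-\log\Big|\frac{\zeta+\frac12}{\zeta-\frac12}\Big|,\qquad\nabla\Psi=\frac1{1+2\Gamma\zeta_1}+\frac1{\bar\zeta^2-\frac14}\cdot
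$$
In the half-plane $\zeta_1\geqslant0$, the only critical points of $\Psi$ are the non-degenerate saddles $\pm\ii\sqrt3/2$, and $\Psi$ vanishes on $\zeta_1=0$. For fixed $\zeta_1>0$, $\Psi$ increases with $|\zeta_2|$ towards $\frac1{2\Gamma}\log(1+2\Gamma\zeta_1)$. On the real axis, $\Psi$ is negative on $(0,\frac12)$ and increases from $-\infty$ to $+\infty$ on $(\frac12,\infty)$. So for $\psi>0$, the level set $\{\Psi=\psi,\ \zeta_1>0\}$ is a regular curve, symmetric about the real axis, with a vertical asymptote at both ends.

Along this curve $|\delta|$ is bounded above and below and tends to $\sigma$, while $\arg\delta$ has an integrable derivative. Let $\Theta(\psi)$ be the total increment of $\arg\delta$. By symmetry, $\vartheta^\pm=\arg\delta(0)-\frac\pi2\pm\frac12\Theta(\psi)$. It remains to see that $\Theta'\neq0$ for small $\psi$ and that $\Theta\to+\infty$ as $\psi\to0$.

As $\psi\to0$, the curve approaches both saddles. Its part outside fixed neighborhoods of the saddles contributes to $\Theta$ a function with bounded derivative, because the integrand and its $\psi$-derivative are $O(\zeta_2^{-2})$. In Morse coordinates $\Psi=x_1x_2$, each saddle contributes $\int_{\psi/r}^rf(x_1,\psi/x_1)\,dx_1/x_1$ with $f$ smooth. Here $f(0,0)>0$, since $\frac14-\zeta^2=1$ at the saddles. Splitting this integral at $\sqrt\psi$ shows that its derivative is $-f(0,0)/\psi+O(\psi^{-1/2})$. Hence $\psi\Theta'(\psi)$ has a negative limit.
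\end{proof}

\section{Main results}

The theorems of the introduction result from the following two statements.

\begin{theorem}\label{closing}
Assume that $\D$ is not a disc, and let $1\leqslant p<2$ and $\eta>0$. For every $2\pi$-periodic vortex loop $(z_k,\Gamma_k)_{k\leqslant N}$ there is a non-degenerate $2\pi$-periodic solution $(\xi_k,\Gamma_k')_{k\leqslant M}$ of \eqref{PV}, with $M>N$, such that at all times
$$
|\xi_k(t)-z_k(t)|+|\Gamma'_k-\Gamma_k|<\eta\quad(k\leqslant N),\qquad\Big\|\sum_{k>N}\Gamma'_k\mathbf u_{\xi_k(t)}\Big\|_{L^p}<\eta.
$$
\end{theorem}

\begin{theorem}\label{desing}
Let $(\xi_k,\Gamma_k)_{k\leqslant M}$ be a non-degenerate $2\pi$-periodic solution of \eqref{PV}. For every small $\varepsilon>0$ there is a $2\pi$-periodic patch solution with $D_k(t)\subset B(\xi_k(t),2\varepsilon)$ and $\omega_k|D_k(t)|=\Gamma_k+O(\varepsilon)$.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{main2} and \ref{main}]
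Since $u=\int\mathbf u_y\,\boldsymbol\omega(y)\,dy$, Theorem \ref{main2} follows from Theorems \ref{closing} and \ref{desing} and from \eqref{cont}. For Theorem \ref{main}, it is then enough to approximate $v$ by the field of a vortex loop.

If $\psi\in C_c^\infty(\D)$, then $\nabla^\perp\psi=\int\mathbf u_y\,\Delta\psi(y)\,dy$. So the $\mathbf u_y$ span a dense subspace of $L^p_\sigma$. Using a partition of unity in time, we may assume that $v=\sum_{i\leqslant m}\epsilon_ia_i(t)\mathbf u_{y_i}$, with $\epsilon_i=\pm1$ and continuous periodic $a_i\geqslant0$. Let $c_i:\R\to\overline\D$ be continuous, equal to a boundary point on $(-\infty,0]$ and to $y_i$ on $[1,\infty)$. For small $\Gamma>0$, place vortices of circulation $\epsilon_i\Gamma$ at the points
$$
c_i\big(a_i(t)/\Gamma-n\big),\qquad n\in\mathbb Z,\quad0\leqslant n\leqslant\max a_i/\Gamma.
$$
For each $i$ and $t$, all of them but at most one lie at $y_i$ or on $\partial\D$. By \eqref{cont}, their field is within $Cm\Gamma$ of $v$. Finally we approximate these paths by smooth paths in $\D$, and we translate each of them by a small generic vector to remove the collisions.
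\end{proof}

\section{A controlled vortex system}\label{sec-control}

In this section and the next one we fix the loop of Theorem \ref{closing}. Adding a very weak vortex if necessary, we assume $N\geqslant2$. Each time we add vortices, $z$ and $H$ refer to the enlarged system.

\subsection{Anchors}

Let $\mathfrak e$ be the three-dimensional space of infinitesimal isometries $\fr(x)=a+\ii bx$, with $a\in\mathbb C$ and $b\in\R$. Define
$$
I_\fr(z)\triangleq\sum_k\Gamma_k\big(-\ii a\cdot z_k+\tfrac b2|z_k|^2\big),\qquad P_\fr(z)\triangleq\sum_k\fr(z_k)\cdot\nabla_kH(z).
$$
Then $\nabla_kI_\fr=-\ii\Gamma_k\fr(z_k)$. We call a vortex loop \emph{balanced} if $\frac d{dt}I_\fr(z)=P_\fr(z)$ for all $\fr\in\mathfrak e$, and if the map $(I,P)$, with values in $\mathfrak e^*\times\mathfrak e^*$, is a submersion at each point of the loop. The first condition says that the force needed to follow the loop,
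\begin{equation}\label{force}
f_k(t)\triangleq\ii\Gamma_k\dot z_k-\nabla_kH(z),
\end{equation}
satisfies $\sum_k\fr(z_k)\cdot f_k=0$ for all $\fr\in\mathfrak e$.

\begin{lemma}\label{anchors}
\begin{enumerate}
\item One can make the given loop balanced by moving its vortices arbitrarily little and adding positive vortices of arbitrarily small total circulation.
\item Add to a balanced loop finitely many fixed vortices, away from its trajectories, with circulation $\gamma_2>0$. If $\gamma_2$ is small, the loop becomes balanced again after a change of the moving vortices which tends to zero uniformly with $\gamma_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathbf n$ be the outer unit normal of $\partial\D$. If $\fr\cdot\mathbf n\geqslant0$ on $\partial\D$, then $\fr\cdot\mathbf n\equiv0$ by the divergence theorem. This forces $\fr=0$, because $\D$ is not a disc. Hence there are distinct points $q_1,\dots,q_m\in\partial\D$ such that the linear forms $\fr\mapsto\fr(q_i)\cdot\mathbf n(q_i)$ span $\mathfrak e^*$ with positive coefficients. Add vortices of circulation $\gamma_1$ at the points
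$$
q_i-\tfrac{\gamma_1^2}{4\pi\mu_i}\,\mathbf n(q_i),\qquad\mu_i>0.
$$
The self-interaction term of such a vortex in $H$ is $\frac{\gamma_1^2}{4\pi}\log r_\D$. Its gradient is a smooth function of $(\mu_i,\gamma_1)$, equal to $-\mu_i\mathbf n(q_i)$ at $\gamma_1=0$. Therefore $(I,P)$, as a function of the original positions $z$ and of $\mu$, extends smoothly to $\gamma_1=0$. There it equals
$$
\Big(I^0_\fr(z),\ P^0_\fr(z)-\sum_i\mu_i\,\fr(q_i)\cdot\mathbf n(q_i)\Big),
$$
where $I^0$ and $P^0$ refer to the original vortices. This map is a submersion, since $I^0$ has rank three when $N\geqslant2$. Put $I_*(t)\triangleq I^0(z(t))$. We can choose smooth positive periodic functions $\mu_i(t)$ such that the map takes the value $(I_*,\dot I_*)$ along the loop. For small $\gamma_1$, the implicit function theorem gives a nearby smooth loop on which $(I,P)=(I_*,\dot I_*)$ and $(I,P)$ is still a submersion. This proves the first point. The second one follows by the same use of the implicit function theorem, with $\gamma_2$ as the parameter.
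\end{proof}

\subsection{Relays}

Let $R>0$. For a triangle $\Delta$ of vortices with sides $r_1,r_2,r_3<2R\sigma$, define
\begin{equation}\label{Phi}
\Phi_{\Delta,i}(z,\sigma)\triangleq R\sigma^2\big(\alpha_i-\tfrac\pi2+\sin\alpha_i\cos\alpha_i\big),\quad\alpha_i\triangleq\arcsin\tfrac{r_i}{2R\sigma}\quad(i\leqslant3),\qquad\Phi_{\Delta,4}\triangleq\tfrac{\operatorname{area}(\Delta)}R\cdot
\end{equation}
These functions are invariant under isometries, and $\partial_{r_i}\Phi_{\Delta,i}=\sigma\cos\alpha_i$. In this section $\sigma=1$.

\begin{lemma}\label{stiff}
There are universal constants $\ell\in(0,2)$ and $\eta_0>0$ with the following property. If $|r_i-\ell R|<2\eta_0R$ for $i\leqslant3$, then $r_i<2R$, the triangle is acute, and some linear combination $W$ of the $\Phi_{\Delta,i}$, seen as a function of the sides, has at $(r_1,r_2,r_3)$ a critical point with positive definite Hessian. Its coefficients depend smoothly on $(r_1,r_2,r_3)$.
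\end{lemma}

\begin{proof}
By scaling, take $R=1$. Let $\mathsf A$ be the area as a function of the sides, and take $W=\mathsf A-\sum_{i\leqslant3}v_i\Phi_{\Delta,i}$ with $v_i=\partial_i\mathsf A/\cos\alpha_i$ at the given point. The Hessian is
$$
\nabla^2\mathsf A+\operatorname{diag}\Big(\frac{\partial_i\mathsf A\,\sin\alpha_i}{2\cos^2\alpha_i}\Big).
$$
At the equilateral triangle of side $2$ we have $\partial_i\mathsf A>0$ and $\cos\alpha_i=0$. So the Hessian is positive definite at the equilateral triangle of side $\ell$ when $\ell$ is close to $2$, and also nearby.
\end{proof}

We call a triangle \emph{admissible} if its sides are as in Lemma \ref{stiff}, and if each circle of radius $R$ through two of its vertices lies in $\D$ and contains no other vortex. This is an open condition on $(z,R)$. A family of triangles is \emph{rigid} if every displacement $\zeta$ which preserves all their sides to first order has the form $\zeta_k=\fr(z_k)$ with $\fr\in\mathfrak e$. The sides of a rigid family form a connected graph on the set of all vortices.

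\begin{lemma}\label{relays}
One can add to a balanced loop fixed positive vortices of arbitrarily small total circulation, move the others arbitrarily little, and choose $R$, so that the new loop is balanced and its admissible triangles form a rigid family at each time.
\end{lemma}

\begin{proof}
Let $n$ be the number of moving vortices, and let $\mathsf K\subset\D$ be a connected compact set containing their trajectories. Choose $20R$ smaller than $\operatorname{dist}(\mathsf K,\partial\D)$ and than their mutual distances at equal times. Let $\Omega\triangleq\bigcup_{y\in\mathsf K}\overline B(y,5R)$. Choose a finite set $\mathsf S$ in the interior of $\Omega$, with no three points on a circle of radius $R$, such that each open disc of radius $\eta_0R/2$ centered in $\Omega$ contains more than $2n$ points of $\mathsf S$.

Let $\mathscr C$ be the finite family of circles of radius $R$ through two points of $\mathsf S$. The trajectories have measure zero. After a small generic translation of $\mathsf S$, they therefore avoid $\mathsf S$ and all intersection points of two circles of $\mathscr C$. Put vortices at the points of $\mathsf S$ and apply Lemma \ref{anchors}-2. For small $\gamma_2$, the trajectories still avoid these points.

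Fix $t$. Each moving vortex lies on at most one circle of $\mathscr C$. Remove from $\mathsf S$ the at most $2n$ points lying on these circles, and call $\mathsf S_t$ what remains. A circle of radius $R$ cannot contain two moving vortices. Hence a circle of radius $R$ through a point of $\mathsf S_t$ contains at most one other vortex. So every triangle which has the right sides and two vertices in $\mathsf S_t$ is admissible.

Consider the equilateral triangles of side $\ell R$ contained in one of the discs $\overline B(y,5R)$, $y\in\mathsf K$. They form a connected set. To each of them we associate a triangle of points of $\mathsf S_t$, by moving the vertices by less than $\eta_0R/2$. If two equilateral triangles are close, the associated triangles are joined by changing one vertex at a time, through admissible triangles. Now a displacement which preserves the sides of a triangle coincides on it with some $\fr\in\mathfrak e$, and $\fr$ is the same for two triangles with a common side. Thus one $\fr$ serves for all the associated triangles. Finally, each vortex is a vertex of one of the equilateral triangles. It therefore forms an admissible triangle with two vertices of the associated one.
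\end{proof}

\subsection{Choice of the controls}

From now on $z^*$ denotes the loop given by Lemmas \ref{anchors} and \ref{relays}. By openness and a partition of unity, there are smooth functions $\chi_\Delta\geqslant0$ on $\T$ with three properties: $\sum_\Delta\chi_\Delta=1$; the triangle $\Delta$ is admissible at $z^*(t)$ for $t\in\operatorname{supp}\chi_\Delta$; and $\{\Delta:\chi_\Delta(t)>0\}$ is rigid for each $t$.

\begin{proposition}\label{control}
There are smooth functions $\mathtt u_{\Delta,i}(t)$ such that $z^*$ solves $\dot z=X_{\mathcal H}$, where
$$
\mathcal H(t,z)\triangleq H(z)+\sum_{\Delta,i}\chi_\Delta(t)\,\mathtt u_{\Delta,i}(t)\,\Phi_{\Delta,i}(z,1),
$$
and such that the variational equation along $z^*$ has no non-zero $2\pi$-periodic solution.
\end{proposition}

\begin{proof}
By rigidity, the symmetric matrix $\mathsf M(t)\triangleq\sum\chi_\Delta\nabla\Phi_{\Delta,i}\otimes\nabla\Phi_{\Delta,i}$ has as its kernel the displacements $(\fr(z^*_k))_k$. Its rank is constant, and the force \eqref{force} is orthogonal to its kernel. So $f=\mathsf M\mathsf b$ for a smooth $\mathsf b(t)$. The choice $\mathtt u_{\Delta,i}=\nabla\Phi_{\Delta,i}\cdot\mathsf b$ makes $z^*$ a solution.

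Let $W_\Delta(t,\cdot)$ be the combination given by Lemma \ref{stiff} at $z^*(t)$. Adding $\lambda\sum\chi_\Delta W_\Delta$ to $\mathcal H$ keeps $z^*$ a solution. The variational operator becomes
$$
\mathcal A_\lambda\zeta\triangleq\ii\Gamma\dot\zeta-\nabla^2\mathcal H\,\zeta-\lambda B\zeta,\qquad B(t)\triangleq\sum_\Delta\chi_\Delta\nabla^2W_\Delta\geqslant0.
$$
We regard it as an operator on real vectors and complexify it. It is an analytic family of Fredholm operators of index zero, and $\mathcal A_0$ is self-adjoint. By the analytic Fredholm theorem, it suffices to prove that $\mathcal A_\lambda$ is injective for non-real $\lambda$. It is then invertible for all real $\lambda$ outside a discrete set.

If $\mathcal A_\lambda\zeta=0$ with $\lambda$ non-real, then $\int\langle B\zeta,\zeta\rangle=0$. Hence $B\zeta=0$ and $\mathcal A_0\zeta=0$, and we may assume that $\zeta$ is real. By Lemma \ref{stiff} and rigidity, $\zeta_k=\fr_t(z_k^*)$ with $\fr_t=a(t)+\ii b(t)x$. Since $\mathcal H-H$ is invariant under isometries,
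$$
(\nabla^2\mathcal H\,\zeta)_k=\ii b\,\nabla_k\mathcal H+\nabla_kP_{\fr_t},\qquad\textnormal{while}\qquad\dot\zeta_k=\dot\fr_t(z_k^*)+\ii b\,\dot z_k^*.
$$
Using $\ii\Gamma\dot z^*=\nabla\mathcal H$, the equation $\mathcal A_0\zeta=0$ becomes $\nabla(I_{\dot\fr_t}+P_{\fr_t})=0$ at $z^*(t)$. As $(I,P)$ is a submersion, $\fr_t=0$.
\end{proof}

\section{Proof of Theorem \ref{closing}}

We add the messenger. It consists of two vortices $z_\pm$ with circulations
$$
\Gamma_\pm\triangleq\pm\tg+\tfrac{\tg s}{2R},
$$
where $\tg$ will be large and $s\to0$ after $\tg$ has been fixed. The symbols $z$ and $H$ still refer to the other vortices, and $H_s$ is the full Hamiltonian. We put
$$
z_+-z_-=s\delta,\qquad x\triangleq\tfrac12(z_++z_-),\qquad\kappa\triangleq\tfrac{\tg^2}{2\pi},\qquad\sigma(z)\triangleq e^{-H(z)/\kappa},
$$
and we work on the energy level $H_s=\kappa\log s$. We denote by $\mathbf e_j$ the $j$-th coordinate vector.

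\subsection{Passage near one vortex}

Fix a vortex $j$ and let $y\triangleq x-z_j$. Define slow variables $Z$ by $Z_k\triangleq z_k$ for $k\neq j$, and let $Z_j$ be the center of vorticity of $z_j,z_+,z_-$. Thus
\begin{equation}\label{Zj}
Z_j=z_j+\tfrac{\tg s}{\Gamma_j}\big(\delta+\tfrac yR\big)+O(s^2).
\end{equation}
Consider states such that $(y/s,\delta)$ lies on the section $\Sigma$ of Lemma \ref{scatter}, for $\Gamma=\Gamma_j$. They have coordinates $(Z,\sigma,\vartheta^-,\vartheta^+)$. On compact sets of these coordinates,
$$
H_s=H(Z)+\kappa\log(s\sigma)+O(s|\log s|)
$$
in $C^1$. On our energy level, $(Z,\vartheta^-,\vartheta^+)$ are therefore coordinates on a transversal section, and $\sigma=\sigma(Z)+o(1)$ in $C^1$.

In the time $\ttt=t/s$, an isolated messenger obeys
\begin{equation}\label{free}
x'=-\frac{\ii\tg}{2\pi\bar\delta},\qquad\delta'=\frac{\ii\tg}{2\pi R\,\bar\delta}\cdot
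\end{equation}
It runs counterclockwise on a circle of radius $R|\delta|$ and center $x+R\delta$. The solutions issued from $Z_j$ in the directions $\vartheta^\pm$ are, with $\sigma=\sigma(Z)$,
$$
\delta^\pm(\ttt)\triangleq\ii\sigma\exp\Big(\ii\vartheta^\pm+\frac{\ii\tg\,\ttt}{2\pi R\sigma^2}\Big),\qquad x^\pm(\ttt)\triangleq Z_j+R\big(\delta^\pm(0)-\delta^\pm(\ttt)\big).
$$

\begin{lemma}\label{passage}
Fix a sign $\pm$. Let $(Z,\vartheta^-,\vartheta^+,\ttt)$ range over a compact set on which $\ttt>0$ and the arc of $x^\pm$ between the times $0$ and $\pm\ttt$ is shorter than a full circle, lies in $\D$, and meets no $Z_k$ with $k\neq j$. Then the solution issued from the section satisfies, at time $t=\pm s\ttt$,
$$
x=x^\pm(\pm\ttt)+o(1),\qquad\delta=\delta^\pm(\pm\ttt)+o(1),\qquad z=Z+s\Big(\pm\ttt X_H(Z)-\frac{\tg}{\Gamma_j}\delta^\pm(0)\,\mathbf e_j+o(1)\Big).
$$
The terms $o(1)$ tend to zero in $C^1$ as $s\to0$. Between the times $0$ and $t$, we have $\delta=O(1)$ and $z-Z=O(s)$.
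\end{lemma}

\begin{proof}
We treat the sign $+$. The equations are real analytic. We complexify the real coordinates and let the data on the section vary in a small complex neighborhood of the real ones, independent of $s$. In the estimates below, the vectors in the denominators stay close to non-zero real directions. The estimates therefore hold for these complex data, and Cauchy's inequalities turn uniform convergence into $C^1$ convergence. The derivatives in $\ttt$ are read from the equations.

In the time $\tau=t/s^2$, and on bounded intervals, $(y/s,\delta)$ solves the three-vortex equations of Lemma \ref{scatter} up to $O(s)$. Suppose next that $|y|\geqslant Cs$, that $|\delta|$ is of order one, and that the messenger is away from $\partial\D$ and from the other vortices. Then, in the time $\ttt$,
\begin{equation}\label{outer}
y'=-\frac{\ii\tg}{2\pi\bar\delta}+O\Big(\frac s{|y|}\Big),\qquad\delta'=\frac{\ii\tg}{2\pi R\,\bar\delta}+O\Big(\frac s{|y|^2}\Big).
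\end{equation}
The three-vortex equations satisfy \eqref{outer} with $s=1$ and $R=\infty$. Integrating from a fixed large time shows that their solution exists for all $\tau\geqslant0$, also for nearby complex data. At $\tau=L$ it is within $O(\log L)$ of its asymptotic uniform motion, and its $\delta$ is within $O(1/L)$ of its limit.

Fix $L$ large, take $s$ small, and start \eqref{outer} at $\ttt=Ls$. The circular motion satisfies $|x^+(\ttt)-Z_j|\geqslant2c\,\ttt$ for some $c>0$. As long as $|y|\geqslant c\,\ttt$, the error terms in \eqref{outer} have integrals $O(s\log(\ttt/Ls))$ and $O(1/L)$. The main terms are Lipschitz functions of $\delta$ alone. Gronwall's lemma gives
$$
|\delta-\delta^+(\ttt)|\leqslant\frac CL,\qquad\big|y-(x^+(\ttt)-Z_j)\big|\leqslant C\,\ttt\,\frac{\log L}L,
$$
with $C$ independent of $L$.

In the equation for $Z_j$, the singular interactions between $z_j,z_+,z_-$ cancel. All the other terms involving the messenger are $O(s)$, since $\Gamma_++\Gamma_-$ and $z_+-z_-$ are $O(s)$. Hence $\dot Z=X_H(Z)+O(s)$ in the time $t$, throughout the passage, and $Z$ moves by $O(s)$. These bounds close the continuity argument. As $L$ is arbitrary, they prove the first two expansions. They also give $\delta+y/R=\delta^+(0)+o(1)$ at the final time, and the third expansion follows from \eqref{Zj}.
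\end{proof}

\subsection{Averaged effect of a circuit}

A \emph{flight} $e$ from vortex $a$ to vortex $b$ is a counterclockwise arc of radius $R\sigma$ joining them. Let $2\alpha\in(0,2\pi)$ be its opening angle and $\hat e\triangleq(z_b-z_a)/|z_b-z_a|$. Then $|z_b-z_a|=2R\sigma\sin\alpha$. Along the flight, $\delta$ turns from $\ii\sigma\hat ee^{-\ii\alpha}$ to $\ii\sigma\hat ee^{\ii\alpha}$. With $\sigma=\sigma(z)$, define
\begin{equation}\label{Ye}
\ttt_e\triangleq\frac{4\pi R\sigma^2\alpha}{\tg},\qquad Y_e\triangleq\ttt_eX_H+\ii\tg\sigma\hat e\Big(\frac{e^{\ii\alpha}}{\Gamma_b}\mathbf e_b-\frac{e^{-\ii\alpha}}{\Gamma_a}\mathbf e_a\Big).
\end{equation}
By \eqref{free}, $\ttt_e$ is the duration of the flight. We shall see that $sY_e$ is the change of the slow variables.

A \emph{circuit} $\fc$ on a triangle $\Delta$ consists of three flights going around $\Delta$. One may choose the short or the long arc on each side, and one of two orientations. This gives sixteen circuits.

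\begin{lemma}\label{circuit}
The circuits on $\Delta$ can be labelled by $\epsilon\in\{\pm1\}^4$ in such a way that
$$
\sum_{e\in\fc}Y_e=-\tg X_{\widehat{\mathcal J}_\fc},\qquad\sum_{e\in\fc}\ttt_e=\frac{2\pi}\tg\,\sigma\partial_\sigma\mathcal J_\fc,
$$
where
$$
\mathcal J_\fc(z,\sigma)\triangleq\tfrac{3\pi}2R\sigma^2+\sum_{i=1}^4\epsilon_i\Phi_{\Delta,i}(z,\sigma),\qquad\widehat{\mathcal J}_\fc(z)\triangleq\mathcal J_\fc\big(z,\sigma(z)\big).
$$
\end{lemma}

\begin{proof}
Put $J_e\triangleq R\sigma^2(\alpha+\sin\alpha\cos\alpha)$. It equals $\frac\pi2R\sigma^2+\Phi_{\Delta,i}$ for the short arc and $\frac\pi2R\sigma^2-\Phi_{\Delta,i}$ for the long one. As a function of the chord $r$ and of $\sigma$, it satisfies $\partial_rJ_e=\sigma\cos\alpha$ and $\sigma\partial_\sigma J_e=2R\sigma^2\alpha$. Hence, at fixed $\sigma$,
$$
\sigma\hat e\big(e^{\ii\alpha}\mathbf e_b-e^{-\ii\alpha}\mathbf e_a\big)=\nabla J_e+\frac{\ii(z_b-z_a)}{2R}(\mathbf e_a+\mathbf e_b).
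$$
Over a circuit, the last terms add up to $-R^{-1}$ times the gradient of the signed area. So $\mathcal J_\fc=\sum_eJ_e-R^{-1}(\textnormal{signed area})$ has the stated form and gives the formula for the durations. Moreover,
$$
\sum_eY_e=\tfrac{2\pi}\tg\,\sigma\partial_\sigma\mathcal J_\fc\,X_H-\tg X_{\mathcal J_\fc(\cdot,\sigma)}.
$$
This equals $-\tg X_{\widehat{\mathcal J}_\fc}$, because $\nabla\sigma=-\sigma\nabla H/\kappa$ and $\tg/\kappa=2\pi/\tg$.
\end{proof}

\subsection{Construction of the periodic orbit}

\textbf{Step 1: choice of $\tg$.} For the circuit $\fc=(\Delta,\epsilon)$, put
$$
\nu_\fc(t)\triangleq\frac{\chi_\Delta(t)}{16}\Big(\frac1{3\pi R}-\frac1\kappa\sum_i\epsilon_i\,\mathtt u_{\Delta,i}(t)\Big).
$$
These weights are non-negative for large $\kappa$, and
$$
-\kappa\sum_\fc\nu_\fc\widehat{\mathcal J}_\fc=-\frac\kappa2\sigma(z)^2+\sum_{\Delta,i}\chi_\Delta\mathtt u_{\Delta,i}\Phi_{\Delta,i}\big(z,\sigma(z)\big)=-\frac\kappa2+\mathcal H+O(\kappa^{-1})
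$$
in $C^2$ near the loop. Also $\sum\nu_\fc\,\sigma\partial_\sigma\mathcal J_\fc=1+O(\kappa^{-1})$. By Proposition \ref{control}, for large $\kappa$ the system
\begin{equation}\label{relaxed}
\dot z=-\kappa\sum_\fc\nu_\fc(t)X_{\widehat{\mathcal J}_\fc}(z)
\end{equation}
has a $2\pi$-periodic solution, arbitrarily close to $z^*$, for which $1$ is not a Floquet multiplier. Along it, each $\Delta$ remains admissible on $\operatorname{supp}\chi_\Delta$ for the radius $R\sigma(z)$. We fix such a $\kappa$.

\medskip
\textbf{Step 2: one circuit at a time.} Divide $\T$ into short intervals $\mathsf I$. On each of them, replace the flow of \eqref{relaxed} by the successive flows of the fields $-\kappa X_{\widehat{\mathcal J}_\fc}$, each run for the time $\int_{\mathsf I}\nu_\fc$. As the mesh tends to zero, the composition of all these flows converges in $C^1$ to the period map of \eqref{relaxed}. We fix a fine mesh. We obtain finitely many \emph{phases} $(\fc_i,\nu_i)$, with times $\nu_i$, whose composition has a fixed point at which $1$ is not an eigenvalue. The corresponding closed path stays close to the solution of Step 1. In each phase, the triangle in use is admissible.

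\medskip
\textbf{Step 3: the itinerary.} During phase $i$, we ask the messenger to run $\lfloor\kappa\nu_i/(\tg s)\rfloor$ times through the circuit $\fc_i$. Between two phases it goes from one triangle to the next by a bounded number of flights along sides of admissible triangles. This is possible because these sides form a connected graph. We get a cyclic sequence of $O(1/s)$ flights $e_n$, where $e_n$ goes from vortex $j_n$ to vortex $j_{n+1}$.

By Lemma \ref{circuit}, the recursion
\begin{equation}\label{scheme}
Z_{n+1}=Z_n+sY_{e_n}(Z_n)
\end{equation}
is a consistent first order scheme for the flows of Step 2. Its period map converges to their composition in $C^1$. So for small $s$ it has a periodic solution $(\bar Z_n)$ near the closed path of Step 2. By variation of constants, the operator
\begin{equation}\label{disc}
(\zeta_n)\mapsto\big(s^{-1}(\zeta_{n+1}-\zeta_n)-DY_{e_n}(\bar Z_n)\zeta_n\big)
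\end{equation}
on periodic sequences has an inverse which is bounded in $\ell^\infty$, uniformly in $s$.

\medskip
\textbf{Step 4: matching.} We look for a solution of the full system which crosses the section at the vortex $j_n$ at a point $(Z_n,\vartheta_n^-,\vartheta_n^+)$, and reaches the next section after a time $s\ttt_n$. The angles $\vartheta_n^-$ and $\vartheta_n^+$ are sought near the final direction of $e_{n-1}$ and the initial direction of $e_n$ at $\bar Z_n$. We choose real representatives of these directions which lie in a fixed compact subset of the range allowed by Lemma \ref{scatter}.

We require that the forward solution from the $n$-th point and the backward solution from the next point agree after the time $s\ttt_n/2$. It is enough to match $x$, $\arg\delta$ and $z$. Indeed, the energy then determines $|\delta|$, as $\partial H_s/\partial|\delta|=\kappa/|\delta|+o(1)$. In these equations we write $Z_{n+1}=Z_n+s\Xi_n$ and treat $\Xi_n$ as an unknown.

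By Lemma \ref{passage}, the equations converge in $C^1$, uniformly in $n$, to the following ones. The matching of $x$ and $\arg\delta$ says that the two circular motions have the same center and the same phase:
$$
(Z_n)_{j_n}+\ii R\sigma e^{\ii\vartheta_n^+}=(Z_n)_{j_{n+1}}+\ii R\sigma e^{\ii\vartheta^-_{n+1}},\qquad\vartheta_n^++\frac{\tg\,\ttt_n}{2\pi R\sigma^2}=\vartheta_{n+1}^-\pmod{2\pi}.
$$
The flight $e_n$ solves this system. It is a non-degenerate solution for $(\vartheta_n^+,\vartheta_{n+1}^-,\ttt_n)$, because $\sin2\alpha\neq0$. The matching of $z$, divided by $s$, then becomes $\Xi_n=Y_{e_n}(Z_n)$, by \eqref{Ye}.

The implicit function theorem in $\ell^\infty$ now gives all the angles, times and $\Xi_n$ as functions of the sequence $\mathbf Z=(Z_n)$, in a neighborhood of $(\bar Z_n)$ independent of $s$. The problem is reduced to
$$
s^{-1}(Z_{n+1}-Z_n)=Y_{e_n}(Z_n)+\mathsf r_n(\mathbf Z),\qquad\|\mathsf r\|_{C^1(\ell^\infty,\ell^\infty)}\to0.
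$$
By the bound on the inverse of \eqref{disc}, this has a periodic solution with $\sup|Z_n-\bar Z_n|\to0$, and the linearized system is invertible there. We have thus found a periodic solution $\xi$ of the full system. A periodic solution of its variational equation which is tangent to the energy level induces variations of the crossing points and flight times. These solve the linearized matching system, so they vanish, and the solution is a multiple of $\dot\xi$. Hence $\xi$ is non-degenerate.

\medskip
\textbf{Step 5: conclusion.} By Lemma \ref{circuit}, the physical time needed to complete the part of the itinerary corresponding to $[0,t]$ is $\int_0^t\sum\nu_\fc\,\sigma\partial_\sigma\mathcal J_\fc$, up to errors which vanish with the mesh and with $s$. By Step 1 this integral is $t+O(\kappa^{-1})$. So the period of $\xi$ is as close to $2\pi$ as we wish, and the vortices other than the messenger stay as close to $z^*(t)$ as we wish. Multiplying all the circulations by a constant close to $1$, we make the period exactly $2\pi$.

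By \eqref{cont}, the field of the anchors and relays is bounded in $L^p$ by a constant times their total circulation. The field of the messenger is $\tg(\mathbf u_{z_+}-\mathbf u_{z_-})+O(s)$ with $z_+-z_-=O(s)$. It tends to zero in $L^p$ as $s\to0$, again by \eqref{cont}. Theorem \ref{closing} is proved. \qed

\section{Proof of Theorem \ref{desing}}

\subsection{Contour equations and functional setting}

We seek patches with vorticities $\omega_k=2c_k$ and boundaries $\theta\mapsto\xi_k(t)+\varepsilon w_k(t,\theta)$, where $w_k:\T^2\to\mathbb C$ is close to $e^{\ii\theta}$. Let $O_k(t)$ be the domain enclosed by $w_k(t,\cdot)$. For parameters $(\mathtt a,\mathtt b)\in[0,1]^M\times[-1,1]^M$, put
$$
c_k\triangleq\frac{\Gamma_k}{2\pi\varepsilon^2}+\mathtt a_k,\qquad\rho_k\triangleq c_k+\varepsilon\mathtt b_k,\qquad\mathcal X_k\triangleq\partial_t+\rho_k\partial_\theta,\qquad n_k\triangleq-\ii\partial_\theta w_k.
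$$
The unknown is $\by=(w,\Lambda,\mu)$, with $\Lambda\in\R^M$ and $\mu\in\R$. We solve
\begin{equation}\label{F}
F_k(\by)\triangleq\mathcal X_kw_k-2c_k\mathbf U(w_k)-\mathcal V_k(w)-\ii\Lambda_kw_k-\mu\mathtt v_k=0,
\end{equation}
where $\mathtt v$ is as in Lemma \ref{onto} and
\begin{align*}
\mathbf U(w)(\theta)&\triangleq-\frac1{2\pi}\int_0^{2\pi}\log|w(\theta)-w(\theta')|\,\partial_\theta w(\theta')\,d\theta',\\
\mathcal V_k(w)&\triangleq\frac1\varepsilon\Big(\sum_m2c_m\varepsilon^2\int_{O_m}(\nabla_x^\perp G_{km})(\xi_k+\varepsilon w_k,\xi_m+\varepsilon y)\,dy-\dot\xi_k\Big).
\end{align*}
Equation \eqref{F} says that the $k$-th boundary is transported by $u+\ii\Lambda_k(x-\xi_k)+\varepsilon\mu\mathtt v_k$. Thus a zero of $F$ with $\Lambda=0$ and $\mu=0$ is a patch solution. Let $\langle\cdot\rangle$ be the mean over $\T^2$. These vector fields are divergence free, so $\int F_k\cdot n_k\,d\theta=\frac d{dt}|O_k|$, and
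\begin{equation}\label{flux}
\langle F_k(\by)\cdot n_k\rangle=0\quad\textnormal{for every }\by.
\end{equation}

Let $\gamma>0$ be a small constant, depending only on $M$ and fixed at the end. Let $\mathscr C_\varepsilon$ be the set of parameters such that, for all $k$ and all $l\in\mathbb Z$,
\begin{equation}\label{dioph}
|l+j\rho_k|\geqslant\gamma j^{-2}\quad(j\geqslant1),\qquad|l+j\rho_k-c_k|\geqslant\gamma j^{-2}\quad(j\geqslant2).
\end{equation}
All functions will depend on $(\mathtt a,\mathtt b)\in\mathscr C_\varepsilon$. For $s\geqslant0$, which now denotes a Sobolev index, $\|\cdot\|_s$ is the norm of the Lipschitz maps from $\mathscr C_\varepsilon$ to $H^{s+2}$. The usual product, composition and interpolation estimates hold for these norms, on $\T^2$ and on $\T^3$.

Let $\mathbf H$ be the Fourier multiplier $\ii\sgn(j)$, where $j$ is the frequency in $\theta$. By \eqref{dioph}, $\mathcal X_k$ is invertible on functions with zero mean, and $\mathcal X_k-c_k\mathbf H$ is invertible on the modes $|j|\geqslant2$. In our norms both inverses are uniformly bounded, with a loss of five derivatives \emph{in $\theta$ only}.

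Finally, write
$$
\log|w(\theta)-w(\theta')|=\log|e^{\ii\theta}-e^{\ii\theta'}|+\log|Qw|,\qquad Qw\triangleq\frac{w(\theta)-w(\theta')}{e^{\ii\theta}-e^{\ii\theta'}}\cdot
$$
The linear map $Q$ loses one derivative. Using the coordinates $y=rw_m(\theta')$ in $\mathcal V_k$, we see that $F$ and its derivatives satisfy tame estimates, with a fixed loss of derivatives and constants $O(\varepsilon^{-2})$.

\subsection{Construction of an approximate solution}

As $G_{km}$ is harmonic in its first variable, there are smooth functions $S_k(t)$ such that the derivative of $x\mapsto\sum_m\Gamma_m\nabla^\perp_xG_{km}(x,\xi_m)$ at $\xi_k$ is the map $y\mapsto S_k\bar y$.

\begin{lemma}\label{approx}
For every $K$ there is $\by_K=(w_K,\Lambda_K,\mu_K)$, smooth in $(t,\theta,\mathtt a,\mathtt b)$, such that $F(\by_K)=O(\varepsilon^K)$, $\Lambda_K=\varepsilon\mathtt b+O(\varepsilon^2)$, $\mu_K=O(\varepsilon)$ and
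\begin{equation}\label{wK}
(w_K)_k=\varepsilon\beta_{k,0}(t)+\big(1+\varepsilon^2\beta_{k,1}(t)\big)e^{\ii\theta}+\varepsilon^2\,\frac{2\pi\ii S_k(t)}{\Gamma_k}\,e^{-\ii\theta}+O(\varepsilon^3),
\end{equation}
with $\beta_{k,0},\beta_{k,1}=O(1)$. These bounds hold for all derivatives in $(t,\theta,\mathtt a,\mathtt b)$.
\end{lemma}

\begin{proof}
The map $\mathbf U$ is invariant under translations, commutes with multiplication by complex constants, and satisfies $\mathbf U(e^{\ii\theta})=\frac\ii2e^{\ii\theta}$. Let $\mathcal D$ be the linearization of $\frac12\partial_\theta w-\mathbf U(w)$ at $e^{\ii\theta}$. For $f=\sum f_je^{\ii j\theta}$, the Fourier series of $\log|e^{\ii\theta}-e^{\ii\theta'}|$ and of $Qf$ give
$$
(\mathcal Df)_j=\tfrac\ii2(j-1)f_j\quad(j\geqslant1),\qquad(\mathcal Df)_j=\tfrac\ii2\big(jf_j+\bar f_{2-j}\big)\quad(j\leqslant0).
$$
Set $w_k=\zeta_k(t)+(1+\varepsilon a_k(t))e^{\ii\theta}+\varepsilon^2f_k$, where $f_k$ has no modes $j=0,1$, and set $\Lambda=\varepsilon\Lambda'$. Then $F$ is smooth in $\varepsilon$ up to $\varepsilon=0$. Since $\mathcal V_k$ is an anti-holomorphic function of $w_k$, its mode $j=1$ is $O(\varepsilon^2)$. So the mode $j=1$ of $F_k$ is $O(\varepsilon)$. Let $\widetilde F$ be obtained from $F$ by dividing this mode by $\varepsilon$. At $\varepsilon=0$, the modes of $\widetilde F_k$ are
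\begin{align*}
j\neq0,1:&\quad\tfrac{\Gamma_k}\pi(\mathcal Df_k)_j-S_k\mathbf 1_{j=-1},\\
j=1:&\quad\dot a_k+\ii(\mathtt b_k-\Lambda'_k),\\
j=0:&\quad\big(\dot\zeta-DX_H(\xi)\zeta-\mu\mathtt v\big)_k-2\sum_m\Gamma_m\re(a_m)\nabla_x^\perp G_{km}(\xi_k,\xi_m)+\tfrac{\Gamma_k}\pi(\mathcal Df_k)_0.
\end{align*}
This affine map vanishes for $\zeta=0$, $a=0$, $\mu=0$, $\Lambda'=\mathtt b$ and $f_k=2\pi\ii S_ke^{-\ii\theta}/\Gamma_k$.

Its linear part has a right inverse on the smooth data $E$ with $\langle E_k\cdot e^{\ii\theta}\rangle=0$ for all $k$. Indeed, one first solves for $f$, and then for $\Lambda'$ and $a$. Adding the same real constant $\lambda/2$ to all the $a_m$ adds $-\lambda\dot\xi$ to the mode $0$, which is then solved by Lemma \ref{onto}.

Suppose now that $\widetilde F=\varepsilon^mE+O(\varepsilon^{m+1})$. Since $n_k=(1+\varepsilon a_k)e^{\ii\theta}+O(\varepsilon^2)$, the identity \eqref{flux} gives $\langle E_k\cdot e^{\ii\theta}\rangle=0$ at order $\varepsilon^{m+1}$. So $E$ can be removed by a correction of order $\varepsilon^m$, and the lemma follows by induction.
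\end{proof}

\subsection{Invertibility of the linearized operator}

Reparametrizing the curves does not change the velocity field. Hence, for scalar functions $q_k$,
\begin{equation}\label{tang}
D_wF_k\big[(q_m\partial_\theta w_m)_m\big]=(\mathcal X_kq_k)\,\partial_\theta w_k+q_k\,\partial_\theta F_k.
\end{equation}
Next, $F_k\cdot n_k=\partial_tw_k\cdot n_k+\partial_\theta[\Psi_k(w_k)]$, where $\Psi_k$ is the stream function of the vector field in \eqref{F}. Differentiate in a direction $\zeta$, put $h_k\triangleq\zeta_k\cdot n_k$, and use $\nabla^\perp\Psi_k(w_k)-\partial_tw_k=\rho_k\partial_\theta w_k-F_k$. This gives
\begin{equation}\label{normal}
n_k\cdot D_wF_k[\zeta]=(\mathcal Lh)_k-\partial_\theta F_k\cdot\ii\zeta_k,
\end{equation}
where
\begin{gather*}
(\mathcal Lh)_k\triangleq(\mathcal X_k-c_k\mathbf H)h_k+\partial_\theta\sum_m\int_0^{2\pi}\mathcal K_{km}(t,\theta,\theta')\,h_m(t,\theta')\,d\theta',\\
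\mathcal K_{km}\triangleq\mathbf 1_{k=m}\frac{c_k}\pi\log|Qw_k|+2c_mG_{km}\big(\xi_k+\varepsilon w_k(\theta),\xi_m+\varepsilon w_m(\theta')\big).
\end{gather*}

\begin{proposition}\label{inverse}
There is an integer $\td\geqslant3$ with the following property. Let $S\geqslant\td$ and $K\geqslant\td$, let $\varepsilon$ be small depending on $S$ and $K$, and let $\|\by-\by_K\|_\td\leqslant\varepsilon^\td$. Then, for $0\leqslant s\leqslant S$,
$$
\|F(\by)\|_s\leqslant\varepsilon^{-\td}(1+\|\by\|_{s+\td}),\qquad\|DF\,\mathbf v\|_0\leqslant\varepsilon^{-\td}\|\mathbf v\|_\td,\qquad\|D^2F[\mathbf v,\mathbf v]\|_0\leqslant\varepsilon^{-\td}\|\mathbf v\|_\td^2,
$$
and there is a linear operator $\mathcal G=\mathcal G(\by)$ such that
$$
\|\mathcal Gf\|_s\leqslant\varepsilon^{-\td}\big(\|f\|_{s+\td}+\|\by\|_{s+\td}\|f\|_\td\big),\qquad\|DF\,\mathcal GF-F\|_0\leqslant\varepsilon^{-\td}\|F\|_\td^2.
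$$
\end{proposition}

\begin{proof}
Only $\mathcal G$ has to be constructed. Below, ``tame'' means an estimate of the displayed form in which the loss of derivatives and the power of $\varepsilon$ are independent of $S$, $K$ and $\td$. We take $\td$ larger than all these losses at the end.

\emph{The normal equation.} Given scalar functions $f_k$ with $\langle f_k\rangle=0$, we solve
\begin{equation}\label{neq}
(\mathcal Lh)_k-\hat\mu\,\mathtt v_k\cdot n_k=f_k.
\end{equation}
The $\theta$-mean of this equation is $\partial_t\bar h_k=\bar f_k$, where the bar denotes the mean in $\theta$. We put $h_k=\partial_t^{-1}\bar f_k+\varepsilon\lambda/2+\tilde h_k$, with $\lambda\in\R$ and $\tilde h_k$ of zero $\theta$-mean, and we move the known first term to the right-hand side.

When $\mathcal L$ acts on $\tilde h$, the terms of $\mathcal K_{km}$ which depend on only one of $\theta,\theta'$ play no role. At $w=w_K$, by \eqref{wK}, what remains of $\mathcal K_{km}$ is
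$$
-\mathbf 1_{k=m}\frac1\pi\re\big(\ii S_ke^{-\ii(\theta+\theta')}\big)+\frac{\Gamma_m}\pi\,\nabla_x\nabla_yG_{km}(\xi_k,\xi_m)\big[e^{\ii\theta},e^{\ii\theta'}\big]+O(\varepsilon).
$$
The main part involves only the modes $\pm1$. Applied to $\tilde h_m=\zeta_m(t)\cdot e^{\ii\theta}$ and differentiated in $\theta$, it gives
$$
-\Big(S_k\bar\zeta_k+\sum_m\Gamma_m\,D_y\nabla^\perp_xG_{km}(\xi_k,\xi_m)\,\zeta_m\Big)\cdot e^{\ii\theta}=-\big(DX_H(\xi)\zeta\big)_k\cdot e^{\ii\theta}.
$$
On these modes $\mathcal X_k-c_k\mathbf H=\partial_t+\varepsilon\mathtt b_k\partial_\theta$. Similarly, the constants $h_m=\varepsilon\lambda/2$ contribute $-\lambda\dot\xi_k\cdot e^{\ii\theta}+O(\varepsilon)$.

So the operator acting on $(\tilde h,\lambda,\hat\mu)$ has the form $\mathcal L_0+\mathcal P$. The operator $\mathcal L_0$ equals $\mathcal X_k-c_k\mathbf H$ on the modes $|j|\geqslant2$, and it equals $\mathbb A(\zeta,\lambda,\hat\mu)_k\cdot e^{\ii\theta}$ on the modes $\pm1$. The remainder $\mathcal P$ is an integral operator in $\theta'$, plus multiples of $\lambda$ and $\hat\mu$. Its kernel and coefficients are bounded in $\|\cdot\|_s$ by $C(\varepsilon+\varepsilon^{-2}\|w-w_K\|_{s+3})$.

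By Lemma \ref{onto} and \eqref{dioph}, $\mathcal L_0$ has a right inverse $\mathcal R_0$ which loses five derivatives in $\theta$ only. We move them onto the kernel of $\mathcal P$. Since $\varepsilon^{-2}\|w-w_K\|_{10}\leqslant\varepsilon$ when $\td\geqslant10$, we get
$$
\|\mathcal P\mathcal R_0f\|_s\leqslant C\big(\varepsilon\|f\|_s+\varepsilon^{-2}\|w-w_K\|_{s+10}\|f\|_0\big).
$$
A Neumann series shows that $\mathcal R_0(\mathrm{Id}+\mathcal P\mathcal R_0)^{-1}$ is a tame right inverse. This solves \eqref{neq}.

\emph{The tangential equation.} Given a complex-valued $f$, solve \eqref{neq} with the right-hand side $f_k\cdot n_k-\langle f_k\cdot n_k\rangle$, and put
$$
\zeta^1_k\triangleq\frac{h_kn_k}{|n_k|^2},\qquad g_k\triangleq\frac{\partial_\theta w_k\cdot\big(f-DF[\zeta^1,0,\hat\mu]\big)_k}{|n_k|^2},\qquad\mathfrak t_k(f)\triangleq\langle g_k\rangle.
$$
Let $\zeta_k\triangleq\zeta_k^1+\mathcal X_k^{-1}(g_k-\langle g_k\rangle)\,\partial_\theta w_k$ and $\mathcal G_0f\triangleq(\zeta,0,\hat\mu)$. The operators $\mathcal G_0$ and $\mathfrak t$ are tame. By \eqref{tang} and \eqref{normal},
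\begin{equation}\label{G0}
(DF\,\mathcal G_0f)_k=f_k-\mathfrak t_k(f)\,\partial_\theta w_k-\langle f_k\cdot n_k\rangle\frac{n_k}{|n_k|^2}+\mathcal E_k,\qquad\|\mathcal E\|_0\leqslant\varepsilon^{-C}\|F\|_C\|f\|_C.
\end{equation}

\emph{The missing directions.} Put $\mathbf v_m\triangleq-\varepsilon^{-1}\partial_{\mathtt b_m}\by_K$ and $r_m\triangleq DF(\by)\mathbf v_m-\mathbf e_m\partial_\theta w_m$. Differentiating $F(\by_K)=O(\varepsilon^K)$ in $\mathtt b_m$ gives
$$
\|r_m\|_s\leqslant C\varepsilon^{K-1}+\varepsilon^{-C}\|\by-\by_K\|_{s+C}.
$$
For $\td$ large, the matrix $(\mathfrak t_k(r_m))$ is therefore small. Let $(b_m)$ solve $b_k+\sum_m\mathfrak t_k(r_m)b_m=\mathfrak t_k(f)$, and define
$$
\mathcal Gf\triangleq\mathcal G_0\Big(f-\sum_mb_mr_m\Big)+\sum_mb_m\mathbf v_m.
$$
This operator is tame, and the terms along $\partial_\theta w_k$ in \eqref{G0} now cancel. Take $f=F$. Then $\langle f_k\cdot n_k\rangle=0$ by \eqref{flux}, and differentiating \eqref{flux} gives $|\langle(r_m)_k\cdot n_k\rangle|\leqslant\varepsilon^{-C}\|F\|_0$. Hence all the remaining terms are quadratic in $F$.
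\end{proof}

\subsection{Construction of solutions and choice of the parameters}

Take $S=200\td$, $K=30\td+1$ and $N_n\triangleq\varepsilon^{-(3/2)^n}$. Let $\Pi_n$ be the projection on the Fourier modes of size at most $N_n$. Starting from $\by^0\triangleq\by_K$, define
$$
\by^{n+1}\triangleq\by^n-\Pi_n\mathcal G(\by^n)F(\by^n).
$$
We claim that $\by^n$ stays in the ball of Proposition \ref{inverse}, and that
\begin{equation}\label{NM}
\|F(\by^n)\|_0\leqslant N_n^{-30\td},\qquad\|\by^n\|_S\leqslant N_n^{30\td}.
\end{equation}
This holds for $n=0$. Assume it up to rank $n$, and write $N=N_n\geqslant\varepsilon^{-1}$ and $F=F(\by^n)$. Then $\|F\|_{S-\td}\leqslant CN^{31\td}$. By interpolation, $\|F\|_{2\td}\leqslant N^{-29\td}$ and $\|\by^n\|_{2\td}\leqslant N^\td$. Hence
$$
\|\mathcal GF\|_\td\leqslant2N^{-27\td},\qquad\|\mathcal GF\|_{S-2\td}\leqslant CN^{32\td}.
$$
The first bound keeps $\by^{n+1}$ in the ball. The second one gives $\|\by^{n+1}\|_S\leqslant CN^{34\td}\leqslant N^{45\td}$. By Taylor's formula,
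$$
\|F(\by^{n+1})\|_0\leqslant N^\td\big(N^{-58\td}+4N^{-54\td}+CN^{35\td-S}\big)\leqslant N^{-45\td}.
$$
This proves \eqref{NM}. The sequence converges in $\|\cdot\|_\td$ to a zero $(w,\Lambda,\mu)$ of $F$, at distance at most $\varepsilon^{26\td}$ from $\by_K$. In particular, $w$ is of class $C^3$.

\medskip
\emph{Removing $\Lambda$.} On $\mathscr C_\varepsilon$ we have $\Lambda=\varepsilon(\mathtt b+\varepsilon\phi(\mathtt a,\mathtt b))$, where $\phi$ is bounded and Lipschitz, uniformly in $\varepsilon$. Extend $\phi$ to all parameters with the same bounds. The equation $\mathtt b=-\varepsilon\phi(\mathtt a,\mathtt b)$ has a solution $\mathtt b(\mathtt a)$, whose size and Lipschitz constant are $O(\varepsilon)$. Along this graph, $j\rho_k$ for $j\geqslant1$ and $j\rho_k-c_k$ for $j\geqslant2$ are increasing functions of $\mathtt a_k$, with slopes between $j/4$ and $2j$. Each of them is within $\gamma j^{-2}$ of an integer only on a set of measure at most $C\gamma j^{-2}$. So \eqref{dioph} fails on a set of $\mathtt a$ of measure at most $CM\gamma$, with $C$ universal. We fix $\gamma<1/(CM)$. Then some $\mathtt a$ satisfies $(\mathtt a,\mathtt b(\mathtt a))\in\mathscr C_\varepsilon$, and at this point $\Lambda=0$.

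\medskip
\emph{Removing $\mu$.} The patches are now transported by $u+\varepsilon\mu\mathtt v_k$. Let $\Gamma_k'=\Gamma_k+O(\varepsilon)$ be their circulations and $m_k(t)$ their centroids, so that
$$
\omega_k\int_{D_k}\nabla^\perp\psi=\Gamma_k'(\dot m_k-\varepsilon\mu\mathtt v_k).
$$
The energy $E=-\frac12\int\boldsymbol\omega\psi$ satisfies
$$
\dot E=-\varepsilon\mu\sum_k\mathtt v_k\cdot\omega_k\int_{D_k}\nabla\psi=-\varepsilon\mu\sum_k|\Gamma_k'|\,\dot\xi_k\cdot\dot m_k.
$$
Since $\dot m_k=\dot\xi_k+O(\varepsilon)$ and $\xi$ is not constant, the last sum has a positive integral over $\T$. As $E$ is periodic, $\mu=0$. We have obtained a $2\pi$-periodic patch solution, and Theorem \ref{desing} is proved. \qed

\end{document}
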